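\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\usepackage[hidelinks]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
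\numberwithin{equation}{section}

\begin{document}

\title[Failure of the energy equality for hypodissipative Navier--Stokes]{Failure of the energy equality for the hypodissipative Navier--Stokes equations up to and beyond the exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unforced Navier--Stokes equations with dissipation $(-\Delta)^\alpha$ on the two and three dimensional torus. We prove that there is $\alpha_0>\frac12$ such that, for every $\alpha\le\alpha_0$, the energy equality fails in the Leray class $L^\infty_tL^2_x\cap L^2_tH^\alpha_x$. This class contains nonzero solutions with zero initial datum. It also contains Leray--Hopf solutions which come to rest in finite time, although viscosity dissipates an arbitrarily small fraction of their energy. The failure of the energy equality was known for $\alpha<\frac13$, and it is impossible for bounded solutions when $\alpha\ge\frac12$. The proof is a convex integration scheme whose building blocks are thin jets that run many times around closed curves.
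\end{abstract}

\maketitle

\textbf{Keywords:} Navier--Stokes equations, fractional dissipation, Leray--Hopf solutions, energy equality, convex integration.

\textbf{2020 Mathematics Subject Classification:} 35Q30, 35A02, 35D30.

\section{Introduction}

On the torus $\T^d=\R^d/\Z^d$, with $d=2$ or $3$, we study the system
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t u+\dv(u\otimes u)+\nabla p+\nu(-\Delta)^\alpha u=0\\
\dv u=0
\end{array}\right.\qquad\text{in }(0,T)\times\T^d,
\end{equation}
for a velocity $u$ and a pressure $p$, where $\nu>0$ and $\alpha\in(0,1)$. Its kinetic and total energies are
\[
e_u(t)=\frac12\int_{\T^d}|u|^2(t,x)\,dx,\qquad
E_u(t)=e_u(t)+\nu\int_0^t\int_{\T^d}|(-\Delta)^{\alpha/2}u|^2\,dx\,dr .
\]
They are finite for distributional solutions in the \emph{Leray class} $L^\infty((0,T),L^2)\cap L^2((0,T),H^\alpha)$. We call such a solution \emph{Leray--Hopf} if $E_u(t)\le E_u(0)$ for every $t$. Smooth solutions satisfy the \emph{energy equality} $E_u(t)=E_u(0)$. It is a basic question whether all solutions in the Leray class do, that is, whether viscosity accounts for every change of the kinetic energy.

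Colombo and De Rosa \cite{CD20} studied the regularity of $E_u$ in the range $\alpha\in(0,\frac12)$. With the commutator method of Constantin, E and Titi \cite{CET94} they showed that $E_u$ is H\"older continuous if $u\in L^\infty_tB^\theta_{3,\infty}$ with $\theta>\alpha$, and constant if in addition $\theta>\frac13$. In the opposite direction, Leray--Hopf solutions on $\T^3$ that violate the energy equality were constructed by Colombo, De Lellis and De Rosa \cite{CDD18} for $\alpha<\frac15$, and by De Rosa \cite{DR19} for $\alpha<\frac13$. These works adapt the H\"older constructions for the Euler equations \cite{DS13,Is18}, and so they stop at Onsager's exponent.

To our knowledge, no example without a force was known for any $\alpha\ge\frac13$. The intermittent solutions of \cite{BV19,BCV22,CL22} allow a much stronger dissipation, but their regularity is far below the Leray class. Non-uniqueness of Leray--Hopf solutions is known with a force \cite{ABC22,MS26} and, for $\alpha=1$, also without it \cite{HWY25,HQSZ26}. There the solutions separate at a singular initial time, and those of \cite{HQSZ26}, for instance, do satisfy the energy equality. For the Euler equations, the schemes of \cite{BMNV21,NV23} give non-conservative solutions in $C_tH^s_x$ for every $s<\frac12$.

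The exponent $\frac12$ is a real obstacle. If $\alpha\ge\frac12$ and $u$ is a bounded solution in the Leray class, then
\[
\int_0^T\|u(t,\cdot+y)-u(t)\|_{L^3}^3\,dt\le2\|u\|_{L^\infty}\int_0^T\|u(t,\cdot+y)-u(t)\|_{L^2}^2\,dt=o(|y|),
\]
and the argument of \cite{CET94} yields the energy equality. Our main result covers the whole range of \cite{CD20} and crosses this threshold.

\begin{theorem}\label{t:main}
There exists $\alpha_0>\frac12$ with the following property. Let $T>0$ and let $u_0,u_1$ be divergence free trigonometric polynomials on $\T^2$ with zero average. For every $\alpha\in(0,\alpha_0]$ and $\nu\in(0,1]$ there is a weak solution
\[
u\in C([0,T],L^2(\T^2))\cap L^2((0,T),H^{\alpha_0}(\T^2))
\]
of \eqref{NS} with $u(0)=u_0$ and $u(T)=u_1$. Its norm in this space is bounded independently of $\alpha$ and $\nu$.
\end{theorem}

In terms of the energy, this has the following consequences.

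\begin{theorem}\label{t:second}
Let $d\in\{2,3\}$, $\alpha\in(0,\alpha_0]$ and $\nu>0$.
\begin{itemize}
\item[(i)] There is a nonzero solution of \eqref{NS} in the Leray class, continuous in $L^2(\T^d)$, with $u(0)=0$.
\item[(ii)] For every $\delta>0$ there is a Leray--Hopf solution $u\in C([0,\infty),L^2(\T^d))$ with $u(0)\ne0$, which vanishes for all large times and satisfies
\[
\nu\int_0^\infty\int_{\T^d}|(-\Delta)^{\alpha/2}u|^2\,dx\,dt\le\delta\,e_u(0).
\]
\end{itemize}
\end{theorem}

We point out two limitations. The number $\alpha_0-\frac12$ given by the proof is very small, and we obtain nothing for $\alpha=1$. Moreover, the energy inequality in (ii) is the one from the initial time. The solutions of \cite{CDD18,DR19} satisfy it from later times as well, and we do not claim this here.

Let us describe the mechanism. Cancelling a Reynolds stress $R$ by a perturbation $w$ of frequency $\lambda$ costs $\|w\|^2_{L^2_tH^\alpha_x}\approx\lambda^{2\alpha}\|R\|_{L^1_{t,x}}$. For $\alpha=\frac12$ this is at least the $L^1_{t,x}$ norm of the force $\dv R$. Hence each step of the scheme has to replace a force by a much smaller one, and not merely by one that oscillates faster.

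We do so with thin jets that run at constant speed along closed curves. Their inertia produces only a centrifugal force, which the pressure transmits to the surrounding fluid. Suppose that the curves have unit size, and that the jets have speed $W$, fill a fraction $\phi$ of the volume and live for a time $\tau$. Starting and stopping them takes a momentum $\phi W$, while they deliver a momentum $\phi W^2\tau$. The gain is the number of turns $K=W\tau$. To keep it, we solve the equation to high order while the jets are running. Very small errors are first concentrated on thin neighbourhoods of the same curves, until they are large enough to be treated by jets. The tails produced by the pressure and by $(-\Delta)^\alpha$ are controlled by pointwise majorants built from the Poisson kernel.

Several ingredients are borrowed. The iteration is of the type introduced in \cite{DS13}, and spatial intermittency comes from \cite{BV19}. Concentration of the stress in time appears in \cite{Is18,BCV22,CL22}, and building blocks that act at different times in \cite{CL22,GR24,BCK24}. High order expansions for large oscillations in the Euler equations were developed by Cheverry \cite{Ch06}.

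\section{Notations and technical preliminaries}

From now on $d=2$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\curl=\nabla^\perp\cdot$. Tensors are symmetric $2\times2$ matrix fields. We set $\cD=\mathbb P\dv$, where $\mathbb P$ is the Leray projection, and write $R\sim R'$ if $\cD R=\cD R'$. Thus $f\,\mathrm{Id}\sim0$ and $\nabla^2f\sim0$ for every scalar $f$. We fix a tensor valued Fourier multiplier $\cR$, homogeneous of degree $-1$, such that $\dv\cR f=f-\fint f$. The smooth cut-off $\Pi_k$ has symbol $1$ on $\{|\xi|\le k/2\}$ and $0$ on $\{|\xi|\ge k\}$.

A \emph{subsolution} is a Lipschitz divergence free field $u$, together with a bounded tensor $R$ called its \emph{stress}, such that
\begin{equation}\label{NSR}
\partial_tu+\cD(u\otimes u+R)+\nu(-\Delta)^\alpha u=0 .
\end{equation}

Let $P_h(x)=\frac h{2\pi}(h^2+|x|^2)^{-3/2}$ be the Poisson kernel. A positive periodic function $g$ is a \emph{$\lambda$-weight} if
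\begin{equation}\label{weight}
g(x)\le(1+\lambda|x-x'|)^3g(x')\quad\text{for all }x,x',\qquad P_h*g\le2g\quad\text{for all }0<h\le\lambda^{-1}.
\end{equation}
Positive constants are $\lambda$-weights, sums of $\lambda$-weights are $\lambda$-weights, and a $\lambda$-weight is a $\lambda'$-weight for $\lambda'\ge\lambda$. Since $P_h*P_{h'}=P_{h+h'}\le2P_{h'}$ for $h\le h'$, the function $P_{h'}*f$ is a $(1/h')$-weight whenever $f\ge0$ is not zero.

Let $\vartheta>0$ be a small absolute constant. We set $\beta=\vartheta^2$ and $\alpha_0=\frac12(1+\vartheta^5)$, and with a frequency $\lambda$ we associate
\begin{equation}\label{param}
\eps=\lambda^{-\vartheta^3},\qquad K=\lambda^{\vartheta^4},\qquad\Gamma=\lambda^{\vartheta^5}=\eps^{-\beta}.
\end{equation}

\begin{definition}\label{d:window}
Let $(u,R)$ be a subsolution on a compact interval $I$. We call $I$ a \emph{window} with parameters $(\lambda,U,m,\rho)$, where $m=m(x)$, if
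\begin{itemize}
\item[(a)] $1\le m\le U\le\lambda$, the function $m^4$ is a $\lambda$-weight, and $\int_{\T^2}m^2\le\Gamma$;
\item[(b)] on $I$ the field $u$ has spectrum in $\{|\xi|\le\lambda\}$, and
\[
|u|\le\Gamma m,\qquad|I|\,|R|\le\frac{\rho\,m^5}{U^4\lambda};
\]
\item[(c)] $\rho\ge\lambda^{-10}$ and $\sqrt\rho\le U\lambda|I|\le\eps$.
\end{itemize}
The \emph{cost} of the window is $c(I)=\rho^{1/6}\lambda^\beta/U$.
\end{definition}

Here $m$ is a majorant for the velocity, $(U\lambda)^{-1}$ is the turnover time, and $\rho U$ is the change of velocity that the stress can cause during $I$. On a window we have
\begin{equation}\label{Rsmall}
\|R(t)\|_{L^1}\le\frac{\rho}{U\lambda|I|}\int_{\T^2}m^2\le\eps\Gamma .
\end{equation}

The letter $C$ denotes absolute constants, which in particular do not depend on $\vartheta$. Constants $C_j$ may depend on $j$ and $\vartheta$. We choose first $\vartheta$ small and then $\lambda$ large, so that
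\[
\Gamma^C\le K,\qquad K^C\le\eps^{-1},\qquad\eps^{-C}\le\lambda^\beta
\]
for each of the finitely many $C$ that occur. We write $f\lesssim g$ for $f\le K^Cg$, and
\[
f=O(g)\qquad\text{if}\qquad|\nabla^jf|\le C_jK^{C(1+j)}g\quad\text{pointwise, for every }j\ge0 .
\]
No time derivative is involved in this notation. A field is \emph{negligible} if each of its spatial derivatives decays faster than every power of $\lambda$, uniformly over all the data.

\section{Proof of the main theorems}

Both theorems follow from the next statement.

\begin{proposition}\label{p:main}
There are $\vartheta>0$ and $\lambda_*$ such that the following holds for all $\alpha\in(0,\alpha_0]$ and $\nu\in(0,1]$. Let $I$ be a window for $(u,R)$ with $\lambda\ge\lambda_*$ and $c(I)\le1$. Then there is a subsolution $(u',R')$ on $I$, with $u'=u$ at the endpoints, and a finite partition of $I$ into windows $I'$ for $(u',R')$ with frequencies $\lambda'\ge\Gamma\lambda$, such that
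\begin{equation}\label{e:main}
\sum_{I'}c(I')\le\frac12c(I),\qquad\sup_{t\in I}\|u'-u\|_{L^2}^2\le\frac C\Gamma,\qquad\int_I\|u'-u\|_{H^{\alpha_0}}^2\,dt\le C\,c(I).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{p:main}}

\subsubsection{Normalization}
We multiply lengths by $\lambda$ and times by $U\lambda$, and we divide $u$ and $m$ by $U$ and $R$ by $U^2$. The torus now has side $\lambda$, and the viscous operator in \eqref{NSR} becomes
\[
\cV=\nu\,U^{-1}\lambda^{2\alpha-1}(-\Delta)^\alpha .
\]
The function $m^4$ is a $1$-weight, and
\begin{equation}\label{normalized}
U^{-1}\le m\le1,\qquad U^2\fint m^2\le\Gamma,\qquad\sqrt\rho\le|I|\le\eps .
\end{equation}
We may replace $R$ by $\Pi_4R$, because the other terms in \eqref{NSR} have spectrum in $\{|\xi|\le2\}$. By Lemma \ref{l:mult}(i) we then have $u=O(m)$, $|I|R=O(\rho m^5)$ and $|I||R|\le C\rho m^5$.

\subsubsection{Stages}\label{s:stages}
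We shall build $(u',R')$ on finitely many consecutive intervals, called \emph{stages}. A stage $I'$ has length at least $\lambda^{-C}$ and comes with parameters $(\Lambda,V,m',\rho')$. We ask that $\Gamma\le\Lambda\le\lambda^C$ and $m\le m'\le V\le\Lambda$, that $(m')^4$ be a $\Lambda$-weight with $\fint(m')^2\le C\log\lambda\fint m^2$, and that on $I'$
\begin{gather}
|u'|\le2\Gamma m',\qquad|\nabla^ju'|\le C_j\lambda^C(\Lambda/\Gamma)^j\quad(j\ge0),\label{st:u}\\
|I'|\,|R'|\le\frac{\rho'(m')^5}{\Gamma V^4\Lambda}.\label{st:R}
\end{gather}
The stage is cut into $N$ equal pieces, where $N$ is such that
\begin{equation}\label{st:N}
\frac{\rho'}N\ge(\lambda\Lambda)^{-10},\qquad\sqrt{\frac{\rho'}N}\le\frac{V\Lambda|I'|}N\le\eps':=\eps\Lambda^{-\vartheta^3}.
\end{equation}

These pieces become windows after a negligible modification. Indeed, replace $u'$ on each stage by $\Pi_\Lambda u'$, which by \eqref{st:u} is a negligible change. At the junction of two stages prescribe the truncation at the smaller of the two frequencies, and match this value by adding on each stage a negligible field which is affine in time. The endpoint values on $I$ are not affected. The new stress is $\Pi_\Lambda R'$ plus a negligible tensor, so by Lemma \ref{l:mult}(i) it satisfies \eqref{st:R} without the factor $\Gamma^{-1}$. Finally $\Lambda^{\vartheta^5}\ge C\log\lambda$. Hence, in the original variables, each piece is a window with parameters $(\lambda\Lambda,UV,Um',\rho'/N)$. The total cost of the $N$ pieces, divided by $c(I)$, is
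\begin{equation}\label{relcost}
N^{5/6}\Big(\frac{\rho'}\rho\Big)^{1/6}\frac{\Lambda^\beta}V .
\end{equation}
We call this number the \emph{relative cost} of the stage.

For most stages we are free to choose the length. We then take $N=\lceil\rho'/(\eps')^2\rceil$ and $|I'|=\sqrt{N\rho'}/(V\Lambda)$, and call the stage a \emph{kick}. For a kick, \eqref{st:N} holds as soon as $\rho'\ge(\lambda\Lambda)^{-10}$, and
\begin{equation}\label{kick}
|I'|\le\frac{\sqrt{\rho'}+\rho'/\eps'}{V\Lambda},\qquad
\text{relative cost}\le\frac{(\rho')^{1/6}+\rho'(\eps')^{-5/3}}{\rho^{1/6}}\,\frac{\Lambda^\beta}V .
\end{equation}

\subsubsection{Decomposition of the stress}
Fix an ellipse centred at the origin which is not a circle, and let $n$ be the signed distance to it. We assume that $n$ is smooth on $\{|n|\le4r\}\subset B_{1/4}$ for some $r>0$. Put $\bn=\nabla n$ and $\bt=\nabla^\perp n$. Fix a nonzero $b_0\in C_c^\infty(-r,r)$ and let $M=b_0(n)^2\,\bt\otimes\bt$. The traceless part of $\oint\bt\otimes\bt\,ds$ is the same on all the parallel curves $\{n=\mathrm{const}\}$, and it is not zero on the ellipse. Hence $\int M$ is not a multiple of the identity.

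Choose $\mu\in[\Gamma^{-1},2\Gamma^{-1}]$ such that $\lambda/\mu$ is an integer. Consider a sum $F$ of nonnegative multiples of rotated copies of $M(\cdot/\mu)$, centred at distinct points of a translate of $\mu\Z^2$. From now on $n,\bn,\bt$ refer to the small ellipses, and $\cA$ is the union of the disjoint annuli $\{|n|<3r\mu\}$. We call $F$ a \emph{family of level} $a\in[U^{-1},1]$ if $a/C\le m\le Ca$ on $\cA$ and
\begin{equation}\label{family}
F=\rho a^5\,b^2\,\bt\otimes\bt,\qquad|b|\le C .
\end{equation}
On each annulus $b$ is a constant multiple of $b_0(n/\mu)$. In particular $b=O(1)$ and $F=O(\rho m^5)$.

\begin{lemma}\label{l:dec}
There are families $F_1,\dots,F_P$, with $P\le\Gamma^4$, and a negligible tensor $E$ such that $\int_IR\,dt\sim F_1+\dots+F_P+E$.
\end{lemma}

\begin{proof}
Let $M^1=M$ and let $M^2$ be its rotation by $\pi/4$. The traceless parts of $\widehat{M^1}(\xi)$ and $\widehat{M^2}(\xi)$ are linearly independent for small $\xi$. Since $\int_IR$ has spectrum in $\{|\xi|\le4\}$, we can solve
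\[
\int_IR\,dt\sim\sum_{i=1}^2f_i*\big(\mu^{-2}M^i(\cdot/\mu)\big)
\]
by applying smooth compactly supported multipliers. Thus $|f_i|\le C\rho m^5$, and $f_i$ has spectrum in $\{|\xi|\le4\}$. Let $J=\lceil\Gamma\rceil$. By Poisson summation, each convolution differs by a negligible tensor from
\[
\sum_{x'\in(\mu/J)\Z^2}J^{-2}f_i(x')\,M^i\Big(\frac{x-x'}\mu\Big).
\]

Next we remove the negative coefficients. The average of all rotations of $M$ is invariant under $O(2)$, so its divergence is a radial field, hence a gradient. Since the trapezoidal rule has infinite order on smooth periodic functions, $-M^i$ is equivalent, up to a negligible tensor, to the sum of the rotations of $M^i$ by the angles $2\pi l/J$, $1\le l<J$.

Finally we group the terms according to $i$, to $l$, to the class of $x'$ modulo $\mu\Z^2$, and to the dyadic number $a$ with $a/2<m(x')\le a$. There are at most $CJ^3\log\lambda$ groups, and by \eqref{weight} each of them is a family.
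\end{proof}

\subsubsection{The slow flow}\label{s:slow}
For a tensor $Z$ let $v=u+\cD Z$ and
\[
\cN(Z)=v\otimes v-u\otimes u+\cV Z .
\]
Then $v$ is a subsolution with stress $R-\partial_tZ-\cN(Z)$. We only use $Z=O(\rho m^5)$. For such tensors Lemma \ref{l:mult} gives $\cD Z=O(\rho m^4)$. Since $u=O(m)$ and $U^{-1}\le m$, it also gives
\begin{equation}\label{Nlip}
\cN(Z)-\cN(Z')=O(\delta\rho m^5)\qquad\text{whenever}\qquad Z-Z'=O(\delta\rho m^5).
\end{equation}

\begin{lemma}\label{l:slow}
Let $[t',t'+\ell]\subset I$ and $Z(t')=O(\rho m^5)$. Let $S(t)=O(s(t)\rho m^5)$ be a tensor, with $\int s\,dt\le1$. Then $Z$ can be extended to this interval so that $v$ has stress $S+O(\ell^5\rho m^5)$ and
\[
Z(t)=Z(t')+\int_{t'}^t(R-S)+O(\ell\rho m^5).
\]
\end{lemma}

\begin{proof}
Put $Z^0=Z(t')+\int_{t'}^t(R-S)$ and $Z^{k+1}=Z^0-\int_{t'}^t\cN(Z^k)$. By \eqref{Nlip} we have $Z^k-Z^{k-1}=O(\ell^k\rho m^5)$. Take $Z=Z^5$.
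\end{proof}

Divide $I$ into $P$ equal intervals $I_1,\dots,I_P$ and set
\[
Z_p(t)=\int_{\min I}^tR-(F_1+\dots+F_p).
\]
At the beginning of $I_p$ we shall have $u'=u+\cD Z_{p-1}$. The interval starts with an \emph{active period} of length at most $\sqrt{\eps\rho}\le\frac12|I_p|$, constructed in \S\ref{s:weak} and \S\ref{s:strong}. At its end,
\begin{equation}\label{goal}
u'=u+\cD Z\qquad\text{with}\qquad Z=Z_p+O(\eps\rho m^5).
\end{equation}

The rest $I'$ of $I_p$ is the \emph{resting stage}. There we set $u'=u+\cD Z$ and move $Z-Z_p$ affinely to zero. For $p=P$ we move it to $-E$ instead, so that $u'=u$ at the end of $I$. By \eqref{Nlip}, on the resting stage $|I'||R'|\lesssim\eps\rho m^5$. Thus \eqref{st:u}--\eqref{st:N} hold with
\[
\Lambda=\eps^{-1/20},\qquad V=1,\qquad m'=m,\qquad N=\lceil\Lambda|I'|/\eps'\rceil\le2\Lambda^{1+\vartheta^3},\qquad\rho'=N\eps^{1/2}\rho .
\]
For \eqref{st:N} we used $|I'|\ge\sqrt\rho/(2\Gamma^4)$. The relative cost is $N\eps^{1/12}\Lambda^\beta\le\eps^{1/40}$.

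The states at the endpoints of each $I_p$ are explicit, so constants do not accumulate as $p$ grows. We can therefore fix one family $F=F_p$, of level $a$. We also fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi=1$, and put $\chi_y=y^{-1}\chi(\cdot/y)$.

\subsubsection{The active period for $\rho a\le\eps^{50}$}\label{s:weak}
In this case we only concentrate the stress. Let
\[
\sigma=(\rho a)^{1/4},\qquad\phi=a^2\sigma^2,\qquad h=\sigma\phi .
\]
Then $\lambda^{-3}\le\sigma\le\eps^{12}$, $\min\{\rho,a\}\ge\sigma^4$ and $h\ge\sigma^{11}$. All the frequencies below satisfy $\Lambda\le\sigma^{-12}$, so that $\eps'\ge\sigma^{1/10}$. Let $\cS_\phi$, $m_\phi$ and $V_\phi=C/\sigma$ be given by Lemma \ref{l:maj} with $\Phi=n$.

On each annulus define
\[
f(n)=\sum_{l\in\Z}T_l\,\chi_h(n-l\sigma),\qquad T_l=\int b(n)^2\Big(1-\frac{|n-l\sigma|}\sigma\Big)_+dn,\qquad F^\sharp=\rho a^5f(n)\,\bt\otimes\bt .
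\]
The tensor $F^\sharp$ is supported in $\cS_\phi$, and $|F^\sharp|\le C\rho a^5/\phi=Ch/\sigma$. In passing from $b^2$ to $f$, the mass on each interval $[l\sigma,(l+1)\sigma]$ is moved to its endpoints and then mollified, without changing its total or its first moment. Hence $f-b^2=\gamma''$, where $\gamma$ is supported in $\{|n|\le2r\mu\}$, $|\gamma|\le C\sigma^2$, and $|\gamma^{(j)}|\le C_j\sigma h^{1-j}$ for $j\ge1$.

Let $\kappa=\Delta n$, so that $\nabla^2(\gamma(n))=\gamma''\,\bn\otimes\bn+\gamma'\kappa\,\bt\otimes\bt$. Let $\gamma_1(n)=\int_0^n\gamma$, and let $\zeta$ be a cut-off supported in the annulus and equal to $1$ on $\{|n|\le2r\mu\}$. Then
\[
\gamma''\,\bt\otimes\bt\sim-\gamma''\,\bn\otimes\bn\sim\gamma'\kappa\,\bt\otimes\bt\sim\nabla^2\big(\zeta\kappa\,\gamma_1(n)\big)-\gamma'\kappa\,\bn\otimes\bn .
\]
In the last expression the terms with $\gamma'$ cancel, and only $\gamma$ and $\gamma_1$ remain. Therefore $F^\sharp\sim F+G$, where $G$ is supported in $\cA$ and
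\[
|G|\lesssim\rho a^5\sigma^2,\qquad|\nabla^jG|\lesssim C_j\,\rho a^5\sigma h^{1-j}\quad(j\ge1).
\]

Put $k_i=2^i/\sigma$ and choose $i_*$ with $k_{i_*}\in[\Gamma/h,2\Gamma/h)$. Let $G_0=\Pi_{k_0}G$ and $G_i=(\Pi_{k_i}-\Pi_{k_{i-1}})G$. Then $G-\sum_{i\le i_*}G_i$ is negligible, and Lemma \ref{l:mult}(i) gives
\begin{equation}\label{Gi}
|G_i|\lesssim\sigma k_i^{-1}\min\{\rho m^5,\sigma^4m^4\}.
\end{equation}

The active period consists of $i_*+2$ kicks, and we define a path $Y(t)$ which is affine on each of them. In the first kick $I_0'$ it goes from $0$ to $\sum_{i\le i_*}G_i$. The following kicks remove $G_{i_*},G_{i_*-1},\dots,G_0$, in this order. The parameters $(\Lambda,V,m',\rho')$ are
\[
(\Gamma k_{i_*},\,V_\phi,\,m_\phi,\,K^C)\ \text{ for the first kick},\qquad(\Gamma k_i,\,1,\,m,\,K^C\rho\sigma)\ \text{ for the removal of }G_i .
\]
By \eqref{kick} the lengths are $\lesssim\sigma^{9/10}h$ and $\lesssim\sqrt{\rho\sigma}/k_i$ respectively. So each kick has length at most $1/\Lambda$, and their total length is at most $\sigma\sqrt\rho$.

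Let $v$ be given by Lemma \ref{l:slow}, with $S=F/|I_0'|$ on $I_0'$ and $S=0$ afterwards. Set $u'=v+w$ with $w=-\cD Y$. Then \eqref{goal} holds at the end of the period, and $u'$ has stress
\[
S+\partial_tY+\Big[\cV Y-v\otimes w-w\otimes v-w\otimes w+O(\sigma^5\rho m^5)\Big].
\]
By \eqref{Gi} and Lemma \ref{l:mult}(ii) we have $|w|+U|\cV Y|\lesssim\sigma^5m^4$. This gives \eqref{st:u}, and it shows that the bracket is $\lesssim\sigma^5m^5$.

On the first kick we replace $S+\partial_tY$ by $F^\sharp/|I_0'|$, which is equivalent to it up to a negligible tensor. Then \eqref{st:R} holds, because $m_\phi\ge V_\phi/C$ on the support of $F^\sharp$, $h/\sigma\lesssim V_\phi/\Lambda$ and $\sigma^5\le V_\phi^{-4}$. On the other kicks \eqref{st:R} follows from \eqref{Gi} and $\sigma^5\le\rho\sigma$. By \eqref{kick}, the relative costs are
\[
\lesssim\sigma^{-1/6}\rho^{-1/6}\sigma^{1-12\beta}\le\sigma^{1/6-12\beta}\qquad\text{and}\qquad\lesssim\sigma^{1/6-12\beta}.
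\]
Their sum over all the kicks is at most $\sigma^{1/10}\le\eps$.

\subsubsection{The active period for $\rho a>\eps^{50}$}\label{s:strong}
In this case we use jets. Their lifetime, volume fraction and spacing are
\[
\tau=\Gamma^2\rho a^3,\qquad\phi=\Big(\frac{a\tau}{\Gamma K}\Big)^2,\qquad\sigma=\phi^{20}.
\]
We record that
\begin{equation}\label{relations}
\eps^{401}\le\phi\le\rho^2a^8,\qquad\frac{K^2\phi}\tau=\rho a^5,\qquad\frac a{\sqrt\phi}=\frac{\Gamma K}\tau\ge\frac K{\Gamma\rho},\qquad U\ge\phi^{-300}.
\end{equation}
The last inequality follows from $c(I)\le1$, which gives $U\ge\eps^9\lambda^\beta$. All the frequencies below satisfy $\Lambda\le\phi^{-22}$, so that $\Lambda^\beta\le\Gamma^C$ and $\eps'\ge\eps/\Gamma$.

\medskip
\emph{Profiles.} A \emph{profile} is a function $f(t,x,\theta)$, with $\theta\in\R/\Z$, which vanishes unless $x\in\cA$ and $|n|\le r\mu$. We write $\langle f\rangle$ for its average in $\theta$, $\tilde f=f-\langle f\rangle$, and $\partial_\theta^{-1}$ for the primitive with zero average. For profiles, the notation $O(\cdot)$ includes the derivatives $\phi\partial_\theta$ along with $\nabla=\nabla_x$. Given a phase $\Phi(t,x)=n+O(\tau)$ on $\cA$, we put $f^\sigma=f(t,x,\Phi/\sigma)$. We shall use the class
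\[
\cX=\big\{\tilde g+\tilde g_*\ :\ g=O(1)\text{ is supported in }\{|\theta|\le\phi\},\ g_*=O(\sigma^{1/2})\big\}.
\]

Let $\Psi$ be a profile with $\langle\Psi\rangle=0$. We set
\[
q=\partial_\theta\Psi,\qquad w=q\,\nabla^\perp\Phi+\sigma\nabla^\perp\Psi,\qquad u'=v+w^\sigma=v+\nabla^\perp(\sigma\Psi^\sigma),
\]
and
\begin{align*}
\cH&=\partial_t\Phi+v\cdot\nabla\Phi,\\
\cE&=\partial_tw+v\cdot\nabla w+w\cdot\nabla v+w\cdot\nabla w+(\nabla^\perp\Psi\cdot\nabla\Phi)\,\partial_\theta w .
\end{align*}
An integration by parts in $\theta$ shows that $\langle\cE\rangle=\dv\langle w\otimes w\rangle$. Hence, by the chain rule,
\begin{equation}\label{twoscale}
\partial_tu'+\dv(u'\otimes u')=\partial_tv+\dv\big(v\otimes v+\langle w\otimes w\rangle\big)+\big(\tilde\cE+\sigma^{-1}\cH\,\partial_\theta w\big)^\sigma .
\end{equation}
The last term has zero average on the torus, since all the others do. We shall always have $w=O(\phi^{-1/2})$. By Lemma \ref{l:osc} and \eqref{relations}, the viscous term $\cV w^\sigma$ is then the divergence of a tensor with
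\begin{equation}\label{viscous}
|\cR\cV w^\sigma|\le\phi^{290}m^5 .
\end{equation}

Fix an odd $\Xi\in C_c^\infty(-1,1)$ with $\int(\Xi')^2=1$. The jets are described by
\[
\Psi_0=\frac K\tau\,b\,\phi\,\Xi(\theta/\phi),\qquad q_0=\partial_\theta\Psi_0 .
\]
By \eqref{family} and \eqref{relations} they satisfy
\begin{equation}\label{jets}
\tau\langle q_0^2\rangle\,\bt\otimes\bt=F,\qquad|q_0|+\frac{|\Psi_0|}\phi\le\frac{Ca}{\Gamma\sqrt\phi}.
\end{equation}
The next lemma, proved in Appendix \ref{A:waves}, says that they can run for a time $\tau$ with almost no stress, and that in doing so they deliver $F$.

\begin{lemma}\label{l:free}
Let $[t',t'+\tau]\subset I$ and $Z(t')=O(\rho m^5)$. On this interval there are $Z=O(\rho m^5)$, $\Phi$ and $\Psi$, with initial values $Z(t')$, $n$ and $\Psi_0$, such that
\[
\Phi=n+O(\tau),\qquad|\partial_t\Phi|\le C\Gamma,\qquad\langle\Psi\rangle=0,\qquad q-q_0\in\cX,
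\]
the field $u'=u+\cD Z+w^\sigma$ has a stress with $|R'|\le\phi^{250}m^5$, and
\[
Z(t'+\tau)=Z(t')+\int_{t'}^{t'+\tau}R\,dt-F+O(\tau\rho m^5).
\]
\end{lemma}

The active period has three parts: we start the jets, let them run as in Lemma \ref{l:free}, and stop them.

In every stage we use the majorant $m_y$ of Lemma \ref{l:maj}, for some $y\in[\phi,1]$, built with the phase at the beginning of that stage. We also take $V=V_y$. The stage will satisfy
\begin{equation}\label{short}
|I'|\le\Lambda^{-1}\le\sigma y/\Gamma^2 .
\end{equation}
Since $|\partial_t\Phi|\le C\Gamma$, the function $\Phi/\sigma$ moves by less than $y$ during the stage. Thus $m_y\ge a/(C\sqrt y)$ on the support of $f^\sigma$, for every profile $f$ supported in $\{|\theta|\le4y\}$.

\medskip
\emph{Running.} We take $y=\phi$ and $\Lambda=K^C/(\sigma\phi)$, and cut the interval of Lemma \ref{l:free} into equal stages with $\eps'/2\le V\Lambda|I'|\le\eps'$. There are at most $\phi^{-22}$ of them. Conditions \eqref{st:u}--\eqref{st:N} hold with $N=1$ and $\rho'=\phi^{200}$. By \eqref{relcost} the total relative cost is at most $\phi$.

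\medskip
\emph{Starting and stopping.} To start the jets we move $\Psi$ affinely from $0$ to $\Psi_0$ in one kick.

Stopping them needs more care, since the final profile $\Psi_{\rm end}$ of Lemma \ref{l:free} is not supported in $\{|\theta|\le\phi\}$. Write $\partial_\theta(\Psi_{\rm end}-\Psi_0)=\tilde g+\tilde g_*$ as in the definition of $\cX$. Let $p_1=\langle g\rangle=O(\phi)$. Let $g_1=O(\phi)$ be the primitive of $g-p_1\chi_\phi$ supported in $\{|\theta|\le\phi\}$, and let $p_2=\langle g_1\rangle=O(\phi^2)$. With
\[
\Psi^y=p_1\,\partial_\theta^{-1}(\chi_y-1)+p_2\,(\chi_y-1)
\]
we have $\Psi_{\rm end}=\Psi_0+\Psi^\phi+(g_1-p_2\chi_\phi)+O(\sigma^{1/2})$. We move $\Psi$ affinely, with one kick for each arrow, along
\[
\Psi_{\rm end}\to\Psi_0+\Psi^\phi\to\Psi^\phi\to\Psi^{2\phi}\to\Psi^{4\phi}\to\dots\to\Psi^{y_*}\to0,\qquad y_*\in(\tfrac18,\tfrac14].
\]
For the starting kick and for the first two arrows we take $y=\phi$. For the arrow that leaves $\Psi^y$ we take that $y$.

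The two \emph{main} kicks are those in which the increment $\Delta\Psi$ of the profile is $\pm\Psi_0$. In all the others, $\Delta\Psi$ is the sum of a term $O(\phi)$ supported in $\{|\theta|\le4y\}$ and a term $O(\sigma^{1/2})$. We choose
\[
\Lambda=\frac{\Gamma^2}{\sigma\phi},\quad\rho'=\Gamma^3\quad\text{for the main kicks},\qquad
\Lambda=\frac{K^C}{\sigma y},\quad\rho'=K^C\rho^2V_y\quad\text{for the others},
\]
where the last exponent $C$ is fixed after the one in $\Lambda$. Then \eqref{short} follows from \eqref{kick}, \eqref{relations} and $\rho\le\eps^2$. In particular all these kicks together last at most $\sigma$, and the active period lasts at most $\tau+\sigma\le\sqrt{\eps\rho}$.

It remains to define $\Phi$ and $v$ on the starting period and on the stopping period. Let $t'$ be the initial time of the period, and let $t''$ be the endpoint that it shares with the running interval. At $t''$ the phase $\Phi''$ is already prescribed. We set
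\[
\Phi(t)=\Phi''-(t-t'')\,v(t')\cdot\nabla\Phi'' .
\]
Now $w$ is determined, and we obtain $v$ from Lemma \ref{l:slow} with $S=\langle w\otimes w\rangle=O(a^2)$. Since $\int S\,dt=O(\eps\rho m^5)$, Lemmas \ref{l:slow} and \ref{l:free} give \eqref{goal}. The equation of $v$ gives $\partial_tv=O(1)$, and hence $\cH=O(\sigma)$.

\medskip
\emph{Estimates for the kicks.} The part of $w$ which does not come from $\Psi_0$ is
\begin{equation}\label{leftover}
\lesssim\frac\phi y\,\mathbf 1_{\{|\theta|\le2y\}}+\phi .
\end{equation}
Together with \eqref{jets} and $K^C\sqrt\phi\le a$, this gives the first bound in \eqref{st:u}. The second follows from the chain rule. For the main kicks one uses that the dependence on $\theta$ is explicit, so that each $\partial_\theta$ costs only $\phi^{-1}$.

In \eqref{twoscale}, the terms containing $\partial_t\Psi$ add up to
\[
\big(\partial_tq\,\nabla^\perp\Phi+\sigma\nabla^\perp\partial_t\Psi\big)^\sigma=\dv\Big(\sigma(\partial_t\Psi)^\sigma\,\frac{\nabla^\perp\Phi\otimes\nabla\Phi+\nabla\Phi\otimes\nabla^\perp\Phi}{|\nabla\Phi|^2}\Big)+f^\sigma,
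\]
where $\langle f\rangle=0$ and $|I'|f=O(\sigma)$. The rest of $\tilde\cE+\sigma^{-1}\cH\partial_\theta w$ is $O(\phi^{-2})$ and has zero average in $\theta$. Lemma \ref{l:osc}, Lemma \ref{l:slow} and \eqref{viscous} therefore provide a stress with
\[
|I'||R'|\le C\sigma|\Delta\Psi|^\sigma+\sigma^2\phi^{-1}m^5+2|I'|\sigma\phi^{-3}m^5 .
\]
The last two terms, and the contribution of the part $O(\sigma^{1/2})$ of $\Delta\Psi$, add up to at most $\phi^6m^5/\Lambda$. This is admissible in \eqref{st:R}, since $\rho'/(\Gamma V^4)\ge\phi^4$.

For a main kick, \eqref{jets} gives $\sigma|\Psi_0|\le C\Gamma V/\Lambda$, which is admissible as well. For the other kicks we have, on the support of the term $O(\phi)$,
\[
\sigma\phi\,\frac{V_y^4\Lambda}{m_y^5}\lesssim\frac\phi{a^2}\Big(\frac{V_y\sqrt y}a\Big)^3V_y\lesssim\frac\phi{a^5}V_y\le\rho^2V_y .
\]
This proves \eqref{st:R} in all cases.

By \eqref{kick} and \eqref{relations}, a main kick has relative cost at most
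\begin{equation}\label{gain}
\Gamma^C\,\frac{\eps^{-5/3}}{\rho^{1/6}}\cdot\frac\rho K=\frac{\Gamma^C}K\Big(\frac\rho{\eps^2}\Big)^{5/6}\le K^{-1/2}.
\end{equation}
This is the gain described in the introduction. Each of the other $C\log\lambda$ kicks has relative cost $\lesssim\rho^{1/6}\le\eps^{1/3}$.

\subsubsection{Conclusion}
The stages of one family have total relative cost at most $3K^{-1/2}$, and there are at most $\Gamma^4$ families. This proves the first inequality in \eqref{e:main}.

The difference $u'-u$ consists of $\cD Z$, which is $\lesssim\rho m$, and of a fast part. In \S\ref{s:weak} the fast part is at most $\sigma m$. In \S\ref{s:strong} it is supported in $\cA$, and by \eqref{jets} and \eqref{leftover} its square has average at most $Ca^2/\Gamma^2$ on every ball of radius $\sigma$. Note that \eqref{leftover} holds with $y=\phi$ on the running interval too. Now \eqref{normalized} gives the second inequality. It also shows that $\|u'-u\|_{L^2}^2\lesssim\rho^2$, in the original variables, on the resting stages.

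On a stage $I'$ the field $u'-u$ has frequency at most $\lambda\Lambda$ in the original variables. Its contribution to the last integral in \eqref{e:main}, divided by $c(I)$, is therefore at most
\[
C\,\Gamma\lambda^{-\beta}\rho^{-1/6}\,\Lambda^{2\alpha_0}|I'|\,\sup_{I'}\|u'-u\|_{L^2}^2 .
\]
For a kick, $\Lambda^{2\alpha_0}|I'|\le\Lambda^\beta N(\rho'/N)^{1/6}/V$, so this quantity is bounded by the relative cost. On each running interval and on each resting stage it adds up to at most $\eps^{-C}\lambda^{-\beta}\le\Gamma^{-4}$. Summing over the stages concludes the proof of Proposition \ref{p:main}. \qed

\subsection{Proof of Theorem \ref{t:main}}
If $u$ solves \eqref{NS} with viscosity $\nu$, then $A\,u(At,x)$ solves it with viscosity $A\nu$. Let $\lambda\ge\lambda_*$ be large, depending only on $u_0$, $u_1$ and $T$. It is enough to join $u_0/\lambda$ to $u_1/\lambda$ on $[0,\lambda T]$ with viscosity $\nu/\lambda$.

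Let $u^0$ be the affine interpolation in time between these two fields. It is a subsolution with stress
\[
R^0=-u^0\otimes u^0-\cR\Big(\partial_tu^0+\frac\nu\lambda(-\Delta)^\alpha u^0\Big).
\]
We have $|u^0|\le B\lambda^{-1}$ and $|R^0|\le B\lambda^{-2}$, with $B=B(u_0,u_1,T)$. Cut $[0,\lambda T]$ into equal intervals $I$ with $\eps/2\le\lambda^{1+\beta}|I|\le\eps$. Each of them is a window with parameters $(\lambda,\lambda^\beta,1,\eps^2/4)$ and cost at most $1$. Let $c_0$ be their total cost.

We apply Proposition \ref{p:main} to every window and iterate. This gives subsolutions $(u^k,R^k)$ with the same initial and final values. The windows of generation $k$ have total cost at most $2^{-k}c_0$, and frequencies at least $\lambda_k=\lambda^{(1+\vartheta^5)^k}$. By \eqref{e:main},
\[
\sup_t\|u^{k+1}-u^k\|_{L^2}^2\le C\lambda_k^{-\vartheta^5},\qquad\int_0^{\lambda T}\|u^{k+1}-u^k\|_{H^{\alpha_0}}^2\,dt\le C2^{-k}c_0 .
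\]
Hence $u^k$ converges in $C_tL^2_x\cap L^2_tH^{\alpha_0}_x$, with bounds independent of $\alpha$ and $\nu$. By \eqref{Rsmall}, $R^k\to0$ in $L^\infty_tL^1_x$, so the limit solves \eqref{NS}. \qed

\subsection{Proof of Theorem \ref{t:second}}
A solution on $\T^2$ gives a solution on $\T^3$ which is independent of $x_3$. The scaling used above multiplies both terms of $E_u$ by $A^2$. It is therefore enough to treat $d=2$ and one value of $\nu$ of our choice. Part (i) is Theorem \ref{t:main} with $u_0=0$ and $u_1\ne0$.

For (ii) take $u_0\ne0$, $u_1=0$ and $T=1$. The bound in Theorem \ref{t:main} does not depend on $\nu$, so for $\nu$ small
\[
D:=\nu\int_0^1\int_{\T^2}|(-\Delta)^{\alpha/2}u|^2\,dx\,dt\le\frac\delta{1+\delta}\,e_u(0).
\]
Extend $u$ by zero for $t\ge1$. The function $E_u$ is continuous, and it attains its maximum at some $t_*\in[0,1]$. Then $u(t_*+\cdot)$ is a Leray--Hopf solution. Its total viscous dissipation is at most $D$, and its initial energy is
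\[
e_u(t_*)\ge E_u(t_*)-D\ge e_u(0)-D\ge\frac{e_u(0)}{1+\delta}.
\]
Thus $e_u(t_*)>0$ and $D\le\delta\,e_u(t_*)$. \qed

\appendix

\section{Weighted estimates}

In both appendices we use the normalized variables of \eqref{normalized}.

\begin{lemma}\label{l:mult}
\begin{itemize}
\item[(i)] Let $(m')^4$ be a $k$-weight, $1\le p\le5$ and $|f|\le(m')^p$. If $\mathsf K$ is a Schwartz function, then $|k^2\mathsf K(k\,\cdot)*f|\le C_{\mathsf K}(m')^p$.
\item[(ii)] If $|f|\le m^4$ and $f$ has spectrum in $\{|\xi|\le k\}$, with $1\le k\le\lambda^C$, then $|\cD f|+U|\cV f|\lesssim k\,m^4$.
\item[(iii)] If $f=O(m^4)$, then $\cD f$ and $U\cV f$ are $O(m^4)$. The same holds with $1$ in place of $m$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the first condition in \eqref{weight}.

The symbol of $U\cV$ is $\nu(\lambda|\xi|)^{2\alpha-1}|\xi|$. The nonzero frequencies of the torus satisfy $\lambda|\xi|\ge1$, so $(\lambda|\xi|)^{2\alpha-1}\le\Gamma^C$ for $|\xi|\le\lambda^C$. Hence the dyadic pieces of $\cD$ and $U\cV$ at frequency $\ell\le2k$ have kernels $\lesssim\ell^3(1+\ell|x|)^{-4}$. Their sum is $\lesssim kP_{1/k}$, and (ii) follows from the second condition in \eqref{weight}.

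For (iii), apply (ii) to $\Pi_1f$. The dyadic piece of $f$ at frequency $\ell\ge1$ is $\lesssim\ell^{-3}m^4$ by (i), while both symbols have size at most $C\Gamma\ell^2$ there. Summing over $\ell$, and repeating the argument for the derivatives of $f$, gives the claim.
\end{proof}

\begin{lemma}\label{l:maj}
Let $\cA$ be the union of the annuli of a family of level $a$. Let $\lambda^{-C}\le\sigma\le\eps$ and $\lambda^{-C}\le y\le1$. Let $\Phi$ satisfy $\frac12\le|\nabla\Phi|\le2$ and $|\nabla^2\Phi|\le K^C$ on $\cA$. Define
\[
\cS_y=\{x\in\cA:\dist(\Phi(x)/\sigma,\Z)\le8y\},\qquad m_y^4=m^4+y^{-2}P_{\sigma y}*(m^4\mathbf 1_{\cS_y}).
\]
Then $m_y^4$ is a $(\sigma y)^{-1}$-weight, and
\[
m_y\le V_y:=C\max\Big\{1,\frac a{\sqrt y}\Big\},\qquad m_y\ge\frac a{C\sqrt y}\ \text{ on }\cS_y\cap\{|n|\le2r\mu\},\qquad\fint m_y^2\le C\log\lambda\fint m^2 .
\]
\end{lemma}

\begin{proof}
Put $h=\sigma y$. The weight property and the upper bound are immediate. The lower bound holds because $\cS_y$ fills a fixed fraction of the ball of radius $h$ around any of the points in question.

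In a ball of radius $\sigma$, the set $\cS_y$ lies within distance $Ch$ of at most $C$ almost straight curves. Therefore $|\cS_y\cap B_s(x)|\le C(hs+ys^2)$ for $h\le s\le1$. Let $\mathsf d(x)=\min\{\sigma,\dist(x,\cS_y)\}$. We sum over dyadic annuli up to radius $1$, and beyond that radius we average over unit balls. By \eqref{weight},
\[
P_h*(m^4\mathbf 1_{\cS_y})\le C\frac{h^2}{(h+\mathsf d)^2}\,m^4+Chy\,P_1*m^4\le C\frac{h^2}{(h+\mathsf d)^2}\,m^4 .
\]
Thus $m_y^2\le Cm^2\sigma/(h+\mathsf d)$. For $h\le s\le\sigma$, the set $\{\mathsf d<s\}$ fills a fraction at most $Cs/\sigma$ of any unit ball. Hence the average of $\sigma/(h+\mathsf d)$ on a unit ball is at most $C\log(2/y)$, and the last estimate follows.
\end{proof}

\section{Oscillating fields}\label{A:waves}

Here the notation is that of \S\ref{s:strong}.

\begin{lemma}\label{l:osc}
Let $g=O(1)$ be a vector or scalar profile with $\langle g\rangle=0$. Then
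\[
|\cR g^\sigma|\le\sigma\phi^{-1}m^5,\qquad|\cR\nabla^\perp\Delta^{-1}g^\sigma|\le\sigma^2\phi^{-1}m^5,\qquad|\cR\cV g^\sigma|\le U^{-1}\phi^{-1}m^5 .
\]
\end{lemma}

\begin{proof}
Expand $g$ in a Fourier series in $\theta$. For $l\ne0$ and $|\xi|\le1/\sigma$, the phase $2\pi l\Phi/\sigma-\xi\cdot x$ has gradient at least $|l|/\sigma$, and each integration by parts gains a factor $\sigma K^C/|l|$. Hence $\Pi_{1/\sigma}g^\sigma$ is negligible. By Lemma \ref{l:mult}(i), the dyadic piece of $g^\sigma$ at a frequency $\ell\ge1/(2\sigma)$ is $\lesssim a^{-5}m^5\min\{1,(\ell\sigma\phi)^{-1}\}$. The three symbols have size at most $C\ell^{-1}$, $C\ell^{-2}$ and $CU^{-1}\Gamma\ell^{\vartheta^5}$ there. We sum over $\ell$ and use $K^Ca^{-5}\le\phi^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:free}]
We take $\tau$ as the unit of time, so that the interval becomes $[0,1]$. The fields $u,v,w,\Psi,Z$ and the operator $\cV$ are multiplied by $\tau$, and $R$ by $\tau^2$. Now $v=O(\tau)$ and $q_0\in\cX$. We measure $Z$ against $\omega=\tau\rho m^5$, which is comparable to $K^2\phi$ on $\cA$. Estimate \eqref{Nlip} now says that a change $O(\delta\omega)$ in $Z$ produces a change $O(\tau\delta\omega)$ in $\cN(Z)$. Note also that $\phi\le\tau\le\eps$.

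We want to make small the three residuals
\[
\cH,\qquad\cG=\nabla^\perp\Phi\cdot\tilde\cE+\sigma\,\partial_\theta^{-1}\curl\tilde\cE,\qquad\cJ=\partial_tZ-R+\langle w\otimes w\rangle+\cN(Z).
\]
They are relevant because $\curl(\tilde\cE^\sigma)=\sigma^{-1}(\partial_\theta\cG)^\sigma$, and because $v$ has stress $\langle w\otimes w\rangle-\cJ$. We work with triples such that
\begin{equation}\label{triple}
\Phi-n,\ \partial_t\Phi=O(\tau),\qquad\langle\Psi\rangle=0,\qquad q-q_0,\ \partial_tq\in\tau\cX,\qquad Z=O(\omega).
\end{equation}

\medskip
\emph{The structure of $\cG$.} Let $\cL=\bt\cdot\nabla$. Expanding the definition of $\cE$, we see that $\cG$ is the zero average part of
\begin{equation}\label{hydro}
\partial_tq+q\,\cL q-\partial_\theta q\,\cL\Psi+Q_1+\sigma Q_2 .
\end{equation}
Here $Q_1$ is a linear combination of $q$, $\nabla q$, $\partial_tq$, $q^2$, $q\nabla q$ and $\partial_\theta q\,\nabla\Psi$. Its coefficients do not depend on $\theta$. They are polynomials without constant term in $v$, $\nabla(\Phi-n)$, $\nabla\partial_t\Phi$ and their spatial derivatives, so they are $O(\tau)$. The term $Q_2=O(1)$ is a polynomial expression in the unknowns, involving spatial derivatives, $\partial_\theta^{\pm1}$, and at most one time derivative of $\Phi$ and $\Psi$.

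If $f,f'\in\cX$, then $\partial_\theta^{-1}f=O(\phi)$ and $\langle ff'\rangle=O(\phi)$, and the zero average parts of $ff'$ and of $\partial_\theta f\,\partial_\theta^{-1}f'$ belong to $\cX$. Moreover $\cL q_0=\cL\Psi_0=0$, because $b$ depends only on $n$. Put $D=\partial_t+q_0\cL$. For $\delta\le\tau$ these facts imply the following.
\begin{itemize}
\item[(1)] If $\Phi$, $\partial_t\Phi$ and $v$ change by $O(\delta)$, then $\cG$ changes by an element of $\delta\cX$, and $\langle w\otimes w\rangle$ by $O(\delta\omega)$.
\item[(2)] If $\Psi$ changes by $\dot\Psi$, where $\langle\dot\Psi\rangle=0$ and both $\dot q=\partial_\theta\dot\Psi$ and $\partial_t\dot q$ lie in $\delta\cX$, then $\langle w\otimes w\rangle$ changes by $O(\delta\omega)$. Up to an element of $\tau\delta\cX$, the change in $\cG$ is the zero average part of $D\dot q-\partial_\theta q_0\,\cL\dot\Psi$.
\end{itemize}

\medskip
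\emph{The iteration.} We start from $\Phi=n$, $\Psi=\Psi_0$ and $Z=Z(0)+\int_0^t(R-\langle w\otimes w\rangle)$. Then
\begin{equation}\label{residuals}
\cH=O(\delta),\qquad\cG\in\delta\cX,\qquad\cJ=O(\delta\omega)
\end{equation}
with $\delta=\tau$. We claim that \eqref{residuals} can be improved from any $\delta\le\tau$ to $\tau\delta$, keeping \eqref{triple} and the initial values. We correct $\Phi$, $\Psi$ and $Z$, in this order.

First we subtract $\int_0^t\cH$ from $\Phi$. Since $v=O(\tau)$, this gives $\cH=O(\tau\delta)$. By (1), the bounds for $\cG$ and $\cJ$ persist.

Next write $\cG=\tilde f$, where $f$ is the sum of a term $O(\delta)$ supported in $\{|\theta|\le\phi\}$ and a term $O(\delta\sigma^{1/2})$. We look for $\dot\Psi$ in terms of a displacement, as in \cite{FR60}. Solve
\[
D^2\zeta=-f,\qquad\zeta=\partial_t\zeta=0\quad\text{at }t=0 .
\]
For fixed $n$ and $\theta$, the operator $D$ is the transport with constant speed $q_0=O(1)$ along a closed curve. Integrating along characteristics, we see that $\zeta$, $\partial_t\zeta$ and $\partial_t^2\zeta$ have the same form as $f$. In particular their averages are $O(\phi\delta)$. Define
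\[
\psi=\partial_\theta^{-1}\tilde\zeta-\int_0^t\big\langle D\partial_\theta^{-1}\tilde\zeta\big\rangle,\qquad\dot\Psi=D\psi .
\]
Then $\dot\Psi$ vanishes at $t=0$, and $\langle\dot\Psi\rangle=0$ because $\langle q_0\rangle=0$. Since $\psi$ and $\partial_t\psi$ are $O(\phi\delta)$, both $\dot q=D\tilde\zeta+\partial_\theta q_0\,\cL\psi$ and $\partial_t\dot q$ lie in $\delta\cX$. The operator $D$ commutes with $\cL$ and with multiplication by $\partial_\theta q_0$. Hence
\[
D\dot q-\partial_\theta q_0\,\cL\dot\Psi=D^2\tilde\zeta=-f-\partial_t^2\langle\zeta\rangle-\big(2q_0\,\partial_t\cL+q_0^2\cL^2\big)\langle\zeta\rangle .
\]
On the right, the second term does not depend on $\theta$, and the third is $O(\phi\delta)$ and supported in $\{|\theta|\le\phi\}$. By (2), after adding $\dot\Psi$ to $\Psi$ we have $\cG\in\tau\delta\cX$, and still $\cJ=O(\delta\omega)$.

Finally we subtract $\int_0^t\cJ$ from $Z$. This gives $\cJ=O(\tau\delta\omega)$. It changes $v$ by $O(\tau\delta)$, so the improved bounds for $\cH$ and $\cG$ persist. The claim is proved.

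\medskip
\emph{Conclusion.} Since $\phi\ge\eps^{401}$, an absolute number of repetitions gives \eqref{residuals} with $\delta\le\phi^{300}$. In particular the exponents hidden in the notation $O(\cdot)$ are absolute constants.

In \eqref{twoscale} we apply Lemma \ref{l:osc} to $\sigma^{-1}\partial_\theta\cG$ and to $\sigma^{-1}\cH\partial_\theta w$, recalling that $\mathbb P=\nabla^\perp\Delta^{-1}\curl$ on fields with zero average. Going back to the previous unit of time multiplies the stresses by $\tau^{-2}\le\phi^{-1}$. Together with \eqref{viscous}, this yields $|R'|\le\phi^{250}m^5$.

The bounds for $\Phi$ and $q$ follow from \eqref{triple} and from $\partial_t\Phi=\cH-v\cdot\nabla\Phi$. The corrections of $Z$ add up to $O(\tau\omega)$. By \eqref{jets}, the initial triple satisfies $\langle w\otimes w\rangle=\tau F+O(\sigma)$ on $\cA$, in the rescaled variables. This gives the formula for the final value of $Z$.
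\end{proof}

\end{document}
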